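\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
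\newcommand{\si}{\sigma}
\newcommand{\ka}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf 1}
\newcommand{\ui}{u_{\rm in}}
\newcommand{\uo}{u_{\rm out}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Scattering for All Finite Energy Solutions\\ of Coupled Wave-Particle Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a scalar wave field in $\R^3$ coupled to a relativistic particle with a spherically symmetric, compactly supported charge density. We prove that every finite energy solution splits, in the global energy norm, into a soliton and a free wave, unless the Fourier transform of the density vanishes on a whole progression of spheres $|k|=\Om,2\Om,3\Om,\dots$ No smallness of the data or of the coupling, no neutrality and no Wiener condition are assumed. The exception cannot be removed: every density of the excluded type admits circular orbits when the coupling is strong. For decaying data we also obtain rates of convergence. The proof rests on the Lax--Phillips translation representation and on a rigidity theorem for radiationless motions.
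\end{abstract}

\section{Introduction}

An accelerated charge loses energy by radiation. One therefore expects that a particle interacting with a field eventually moves uniformly, carrying its own field along, while the rest of the field travels to infinity as a free wave. For non-integrable equations such asymptotics are usually derived for initial states near a soliton, by the modulation method of Soffer and Weinstein \cite{SW} and Buslaev and Perelman \cite{BP}. Here we are interested in arbitrary initial states.

We study the real field $\psi(x,t)$, $x\in\R^3$, and the particle with position $q$ and momentum $p$ which obey
\begin{equation}\label{sys}
\begin{array}{ll}
\dot\psi(x,t)=\pi(x,t),\qquad&\dot\pi(x,t)=\Delta\psi(x,t)-\rho(x-q(t)),\\[2mm]
\dot q(t)=p(t)/\sqrt{1+p^2(t)},\qquad&\dot p(t)=\displaystyle\int\psi(x,t)\na\rho(x-q(t))\,dx.
\end{array}
\end{equation}
The energy of this system is
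\begin{equation}\label{ham}
\cH=\frac12\int\big(|\pi|^2+|\na\psi|^2\big)dx+\int\psi(x)\rho(x-q)\,dx+\sqrt{1+p^2}.
\end{equation}
We write $F=(\psi,\pi)$ and $Y=(F,q,p)$. For $a,v\in\R^3$ with $|v|<1$ there is a soliton solution $F=F_v(x-vt-a)$, $q=vt+a$. Our main result is the asymptotics
\begin{equation}\label{as}
\dot q(t)\to v_\pm,\qquad F(t)=F_{v_\pm}(\cdot-q(t))+W_0(t)\Psi_\pm+r_\pm(t),\qquad t\to\pm\infty,
\end{equation}
for \emph{all} solutions of finite energy. Here $W_0(t)$ is the free wave group, and $r_\pm(t)\to0$ in the global energy norm.

The real charge density is always supposed to satisfy
\begin{equation}\label{ro}
\rho\in H^2(\R^3),\qquad \rho(x)=\rho_1(|x|),\qquad \rho(x)=0\ \text{ for }|x|\ge R,\qquad\rho\not\equiv0.
\end{equation}
Its Fourier transform $\hat\rho(k)=(2\pi)^{-3/2}\int e^{ikx}\rho(x)dx$ is radial and entire, so the set
\begin{equation}\label{Z}
Z:=\{0\}\cup\{\lam\in\R:\ \hat\rho(k)=0\text{ for }|k|=|\lam|\}
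\end{equation}
is discrete. The Wiener condition of \cite{IKV} is the requirement $Z=\{0\}$. We replace it by the \emph{nonresonance condition}
\begin{equation}\label{NR}
\text{there is no }\Om>0\text{ such that }\Om\Z\subset Z.
\end{equation}
It holds whenever $Z$ is finite, and also for many infinite $Z$. For example, if $\rho(x)=(1-x^2)_+^2$, then $Z$ is the infinite set of roots of $(\lam^3-15\lam)\cos\lam=(6\lam^2-15)\sin\lam$. The inclusion $\Om\Z\subset Z$ would give $\cos n\Om\to0$, which contradicts $\cos2n\Om=2\cos^2n\Om-1$. A density violating \eqref{NR} is called \emph{resonant}. The convolution of any density with the uniform measure on a sphere is resonant.

Condition \eqref{NR} is sharp in the following sense: it holds \emph{if and only if} \eqref{as} is true for all finite energy solutions and all densities $e\rho$, $e\ne0$. Even for a resonant density we show that the limits $v_\pm=\lim q(t)/t$ exist, and that \eqref{as} can fail only when $v_\pm=0$.

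Let us compare this with earlier results. Komech, Spohn and Kunze \cite{KSK} discovered that the finiteness of the radiated energy forces $\ddot q\to0$ if $\hat\rho$ has no zeros. Komech and Spohn \cite{KS} combined this with orbital stability. For data with suitable spatial decay they obtained the convergence of $\dot q$, and the convergence of the field to a soliton in local seminorms. For the system \eqref{sys}, asymptotics in the global norm were known in two perturbative regimes. Imaikin, Komech and Spohn \cite{IKS} treated weak coupling. Imaykin, Komech and Vainberg \cite{IKV} treated data which are close to a soliton in a norm with the weight $|x|^{4+\delta}$, $0<\delta<1/2$. They assumed the Wiener condition and the vanishing of all moments of $\rho$ of order $\le4$, and obtained a remainder $\cO(|t|^{-\delta})$. We remove the closeness and the moment conditions, weaken the Wiener condition, and get $\cO(|t|^{-7/2-\delta})$ for the same weight.

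For the Maxwell--Lorentz equations, Germain \cite{Ger} proved scattering for all finite energy data when the charge is small, and the analogue of \cite{IKV} is in \cite{IKS11}. Rates and scattering for a nonrelativistic particle in a confining potential were obtained in \cite{KKS} under the Wiener condition. For the two-dimensional Maxwell--Lorentz equations the Wiener condition was avoided in \cite{KK23}. That work and its recent extension \cite{Kop} concern data near a soliton and densities with vanishing moments. Imaykin \cite{Im} showed that there is no global attraction to the solitons of \eqref{sys} in the energy norm, so the free wave in \eqref{as} cannot be dropped. Further references can be found in the survey \cite{KK20}.

Several ideas below are borrowed. The use of the radiated energy and of the time variable $t-\om\cdot q(t)$ comes from \cite{KSK}, and the energy-momentum argument for orbital stability from \cite{KS}. The spectral analysis of limit trajectories is in the spirit of \cite{KK07}. The equation of motion is regarded as a linear integral equation for the acceleration in \cite{IKS,Ger}. The fact that a periodic motion does not radiate when $\hat\rho$ vanishes at all its harmonics goes back to Schott \cite{Sch}, and self-sustained oscillations were discussed by Bohm and Weinstein \cite{BW}; see also \cite{Sp}. The new points are the following.

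\medskip
I. We prove a converse to Schott's observation: if a non-uniform radiationless motion exists, then $\rho$ is resonant. No periodicity or boundedness of the motion is assumed. This statement replaces the Wiener Tauberian theorem. Its last step adapts the use of Cohen's idempotent theorem in the theory of tilings \cite{Mey,LM,KL}.

II. In the translation representation of Lax and Phillips \cite{LP} the solitons have compact support, whatever the total charge. This gives an exact splitting of the field into incoming, bound and outgoing parts, and the Coulomb tails cause no difficulty.

III. The acceleration satisfies a Volterra equation with finite memory, whose coefficients converge as soon as $\dot q$ does. The rates follow without symplectic projection and without smallness.

\medskip
The results are stated in Section 2. Section 3 introduces the translation representation. In Section 4 we split the field and reduce the convergence of the velocity to the rigidity of radiationless motions, which is proved in Sections 5--7. Section 8 deals with the decay of the acceleration. The main theorem is proved in Section 9, and resonant densities are studied in Section 10. Appendix A contains a spectral computation.

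\section{Main Results}

\subsection{Existence of Dynamics}

Let $\dot H^1$ be the completion of the real space $C_0^\infty(\R^3)$ in the norm $\|\na\psi\|_{L^2}$.

\begin{definition}
i) $\cF=\dot H^1\oplus L^2$, with $\|F\|_\cF^2=\|\na\psi\|_{L^2}^2+\|\pi\|_{L^2}^2$, and $\cE=\cF\oplus\R^3\oplus\R^3$.

ii) For $\si>0$, $\cE_\si$ consists of the states $Y\in\cE$ such that $(1+|x|)^\si(|\na\psi|+|\pi|)\in L^2$.
\end{definition}

The space $\cE_\si$ contains the space denoted by the same symbol in \cite{IKV}.

\begin{pro}[{\cite{KSK}, \cite[Proposition 2.2]{IKV}}]\label{ex}
Let \eqref{ro} hold and $Y_0\in\cE$. Then \eqref{sys} has a unique solution $Y\in C(\R,\cE)$ with $Y(0)=Y_0$. The energy \eqref{ham} is conserved, and $|\dot q(t)|\le\ov v<1$ for $t\in\R$, where $\ov v$ depends on $Y_0$.
\end{pro}

\subsection{Solitons and Main Result}

For $|v|<1$ the soliton field $F_v=(\psi_v,\pi_v)\in\cF$ and the momentum $p_v$ are given by
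\begin{equation}\label{sol}
\hat\psi_v(k)=-\frac{\hat\rho(k)}{k^2-(k\cdot v)^2},\qquad\pi_v=-v\cdot\na\psi_v,\qquad p_v=\frac v{\sqrt{1-v^2}}.
\end{equation}
The soliton states are $S_{a,v}=(F_v(\cdot-a),a,p_v)$.

\begin{definition}
A solution \emph{scatters} as $t\to\pm\infty$ if $\ddot q(t)\to0$ and \eqref{as} holds with some $|v_\pm|<1$, $\Psi_\pm\in\cF$ and $\|r_\pm(t)\|_\cF\to0$.
\end{definition}

One more condition is needed for the rates, and only when the particle comes to rest:
\begin{equation}\label{S}
\int\frac{|\hat\rho(k)|^2}{\lam^2-k^2}\,dk\ne3\qquad\text{for all }\lam\in Z\setminus\{0\}.
\end{equation}
The integral converges since $\hat\rho$ vanishes for $|k|=|\lam|$. Condition \eqref{S} is void under the Wiener condition. For any $\rho$, it holds for $e\rho$ with at most countably many exceptional $e$.

In the next theorem the two signs are treated independently.

\begin{theorem}\label{main}
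Let \eqref{ro} hold, and let $Y(t)$ be the solution to \eqref{sys} with an arbitrary $Y_0\in\cE$.

i) The limits $v_\pm=\lim_{t\to\pm\infty}q(t)/t$ exist.

ii) If \eqref{NR} holds, or if $v_\pm\ne0$, then the solution scatters as $t\to\pm\infty$.

iii) Suppose that \eqref{NR} and \eqref{S} both hold, or that $v_\pm\ne0$. Let $Y_0=S_{a,v}+X_0$, where $S_{a,v}$ is any soliton state and $X_0\in\cE_\si$, $\si>0$, is of any size. Then, as $t\to\pm\infty$,
\begin{equation}\label{rate1}
|\ddot q(t)|+|\dot q(t)-v_\pm|+\|r_\pm(t)\|_\cF=\cO(|t|^{-\si}).
\end{equation}
If $\si>1/2$, there exist $a_\pm\in\R^3$ such that
\begin{gather}
q(t)=v_\pm t+a_\pm+\cO(|t|^{1/2-\si}),\label{rate2}\\
\|F(t)-F_{v_\pm}(\cdot-v_\pm t-a_\pm)-W_0(t)\Psi_\pm\|_\cF=\cO(|t|^{1/2-\si}).\label{rate3}
\end{gather}
If the fields in $X_0$ have compact support, the remainders in \eqref{rate1}--\eqref{rate3} decay exponentially.
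\end{theorem}

In particular, moving solitons are asymptotically stable in the energy space for every density.

\begin{cor}\label{stab}
Let \eqref{ro} hold and $|v|<1$. If $v=0$, assume also \eqref{NR}. If $d:=\|Y_0-S_{a,v}\|_\cE$ is sufficiently small, then the solution scatters in both time directions, and $|v_\pm-v|+\|\Psi_\pm\|_\cF\le C(\rho,v)\,d$.
\end{cor}

The second theorem describes what happens without \eqref{NR}.

\begin{theorem}\label{res}
Let $\rho$ satisfy \eqref{ro} and be resonant. Consider \eqref{sys} with the density $e\rho$. There exist $0<e_0\le e_1<\infty$, depending only on $\rho$, with the following properties.

i) If $0<|e|<e_0$, then all finite energy solutions scatter in both time directions.

ii) If $|e|>e_1$, then there is a finite energy solution with $q(t)=r(\cos\Om t,\sin\Om t,0)$ for some $r,\Om>0$. This solution does not scatter.
\end{theorem}

\begin{remarks}
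i) Under the hypotheses of \cite[Theorem 2.5]{IKV}, Theorem \ref{main} iii) applies with $\si=4+\delta$. The decay exponents for the velocity, the position and the field in \cite{IKV} are $1+\delta$, $2\delta$ and $\delta$. They become $4+\delta$, $7/2+\delta$ and $7/2+\delta$.

ii) The constants in \eqref{rate1}--\eqref{rate3} depend on the solution. We claim no rate when $v_\pm=0$ and \eqref{S} fails. For resonant $\rho$ and $e_0\le|e|\le e_1$ we do not decide whether all solutions scatter.
\end{remarks}

By the symmetry $(\psi,\pi,q,p)(t)\mapsto(\psi,-\pi,q,-p)(-t)$, we need only consider $t\to+\infty$.

\section{Translation Representation}

For functions of one variable we write $\tilde g(\lam)=\int e^{-i\lam s}g(s)ds$, and call $\supp\tilde g$ the \emph{spectrum} of $g$. Let $\cR f(s,\om)$ be the integral of $f$ over the plane $\om\cdot x=s$, where $\om\in S^2$. By \eqref{ro}, the function $h(s):=\cR\rho(s,\om)$ does not depend on $\om$, is even, and vanishes for $|s|\ge R$. Moreover,
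$$\tilde h(\pm|k|)=(2\pi)^{3/2}\hat\rho(k).$$
Hence $h\in H^3(\R)\subset C^2(\R)$, and $Z$ is the set of real zeros of $\widetilde{h'}(\lam)=i\lam\tilde h(\lam)$. This is a nonzero entire function of exponential type, so Jensen's formula gives
\begin{equation}\label{count}
\#(Z\cap[-L,L])\le CL,\qquad L\ge1.
\end{equation}
Let $d\mu(\om)$ be the area element of $S^2$ divided by $8\pi^2$. Denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $\cL:=L^2(\R\times S^2,ds\,d\mu)$. We set
$$\cT F:=\pa_s^2\cR\psi-\pa_s\cR\pi,\qquad h_q(s,\om):=h(s-\om\cdot q),\qquad h'_q(s,\om):=h'(s-\om\cdot q).$$

\begin{lemma}\label{LP}
The map $\cT$ extends to a unitary operator $\cF\to\cL$, and $(\cT W_0(t)F)(s,\om)=(\cT F)(s-t,\om)$. Furthermore,
\begin{gather}
\cT F_v(\cdot-q)=\frac{h_q}{1-\om\cdot v},\qquad\cT(0,-\rho(\cdot-q))=h_q',\qquad\int\psi(x)\rho(x-q)dx=-\langle\cT F,h_q\rangle,\label{Tsol}\\
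\iint_{|s|>r}|\cT F|^2ds\,d\mu\le2\int_{|x|>r}(|\na\psi|^2+|\pi|^2)dx,\qquad r>0.\label{Tw}
\end{gather}
\end{lemma}

\begin{proof}
The first two assertions are classical \cite[Chapter IV]{LP}. Indeed, the Fourier transform of $\cT F$ in $s$ equals
\begin{equation}\label{TF}
-(2\pi)^{3/2}\big(\lam^2\hat\psi(-\lam\om)+i\lam\hat\pi(-\lam\om)\big).
\end{equation}
By Plancherel's theorem, $\pa_s^2\cR$ maps $\dot H^1$ isometrically onto the functions which are even under $(s,\om)\mapsto(-s,-\om)$, and $\pa_s\cR$ maps $L^2$ isometrically onto the odd ones. Since $\cR\Delta=\pa_s^2\cR$, a free wave satisfies $(\pa_t+\pa_s)\cT F=0$.

The first two formulas in \eqref{Tsol} follow from \eqref{TF} and \eqref{sol}. The soliton with $v=0$ satisfies $\Delta\psi_v=\rho$ and $\pi_v=0$. Hence $\int\psi\rho(x-q)dx=-\langle F,F_v(\cdot-q)\rangle_\cF$ for $v=0$, which is the third formula. Finally, $\cT F=\om\cdot\pa_s\cR\na\psi-\pa_s\cR\pi$, and the parts of $\na\psi$ and $\pi$ in the ball $|x|\le r$ do not contribute for $|s|>r$. This gives \eqref{Tw}.
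\end{proof}

Let $Y(t)$ be a finite energy solution. Put
$$u(t)=\cT F(t),\qquad\ui=u(0),\qquad v(t)=\dot q(t),\qquad\theta_\om(t)=t-\om\cdot q(t).$$
Note that $1-\ov v\le\dot\theta_\om\le2$. By Lemma \ref{LP} and the Duhamel formula, the equations for $F$ and $p$ in \eqref{sys} are equivalent to
\begin{gather}
u(s,\om,t)=\ui(s-t,\om)+\int_0^th'(s-t+\theta_\om(\tau))\,d\tau,\label{duh}\\
\dot p(t)=\Phi(t),\qquad\text{where }\ \Phi(t):=-\langle u(t),\om h'_{q(t)}\rangle.\label{force}
\end{gather}
The energy equals $\sqrt{1+p^2}+\frac12\|u-h_q\|^2$ up to a constant. Thus $\|u(t)\|$ is bounded, and $\dot p$ is bounded and continuous. The same is true of
\begin{equation}\label{Bv}
\dot v=B_v\dot p,\qquad B_v:=\sqrt{1-v^2}\,(I-v\otimes v).
\end{equation}

\begin{lemma}\label{bal}
Let $q$ be any $C^1$ trajectory, let $\ui\in\cL$, and define $u$ and $\Phi$ as in \eqref{duh}, \eqref{force}. Then
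$$\frac d{dt}\,\frac12\|u-h_q\|^2=-\dot q\cdot\Phi,\qquad\frac d{dt}\,\frac12\langle u,\om u\rangle=-\Phi.$$
\end{lemma}

\begin{proof}
After the shift $s\mapsto s+t$, both $u$ and $h_q$ are $C^1$ functions of $t$ with values in $\cL$. Their derivatives are the shifts of $h_q'$ and $(1-\om\cdot\dot q)h_q'$. It remains to use $\int hh'ds=0$.
\end{proof}

Therefore the total momentum $\cP=p+\frac12\langle u,\om u\rangle$ of a solution is conserved. For a soliton it equals
$$P(v)=p_v+\frac12\|h\|_{L^2(\R)}^2\int\frac{\om\,d\mu}{(1-\om\cdot v)^2}.$$
The Jacobi matrix of $P$ is $B_v^{-1}+\|h\|_{L^2}^2\int\om\otimes\om\,(1-\om\cdot v)^{-3}d\mu\ge I$. Hence
\begin{equation}\label{mon}
|P(v)-P(w)|\ge|v-w|,\qquad|v|,|w|<1.
\end{equation}

\section{Decomposition of the Dynamics}

\subsection{Outgoing Wave and Bound Field}

Let us set $T:=2R/(1-\ov v)$ and
\begin{equation}\label{G}
G(s,\om):=\int_0^\infty h'(s+\theta_\om(\tau))\,d\tau,\qquad\uo:=\ui+G.
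\end{equation}
All remainders will be estimated by the three quantities
\begin{gather*}
\osc(t):=\max_{t-T\le\tau\le t}|v(\tau)-v(t)|,\\
\eta(t):=\Big(\iint_{|s+\theta_\om(t)|\le R}\ui^2\,ds\,d\mu\Big)^{1/2},\qquad
E(t):=\iint_{s+\theta_\om(t)\le R}(\ui^2+\uo^2)\,ds\,d\mu.
\end{gather*}

\begin{lemma}\label{dec}
We have $\uo,G\in\cL$, and $\eta(t),E(t)\to0$ as $t\to\infty$. Put $\Psi_+:=\cT^{-1}\uo$ and $P_+:=\cP-\frac12\langle\uo,\om\uo\rangle$. Then for $t\ge T$
\begin{align}
\|F(t)-F_{v(t)}(\cdot-q(t))-W_0(t)\Psi_+\|_\cF&\le C\big(\osc(t)+E^{1/2}(t)\big),\label{e1}\\
|P(v(t))-P_+|&\le C\big(\osc(t)+\eta(t)+E(t)\big),\label{e2}\\
|\dot v(t)|&\le C\big(\osc(t)+\eta(t)\big).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
Let $t\ge0$ and $y=s-\om\cdot q(t)$. The argument of $h'$ in \eqref{duh} is $y-\theta_\om(t)+\theta_\om(\tau)$. It exceeds $R$ if $y>R$ and $\tau\ge t$, and it is less than $-R$ if $y<-R$ and $\tau\le t$. Hence
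\begin{equation}\label{split}
u(s,\om,t)=\begin{cases}\uo(s-t,\om),&y>R,\\ \ui(s-t,\om)+b(y,\om,t),&y\le R,\end{cases}
\end{equation}
where the \emph{bound field} is
$$b(y,\om,t):=\one_{|y|\le R}\int_0^th'(y-\theta_\om(t)+\theta_\om(\tau))\,d\tau.$$
By \eqref{split}, the norm of $\uo$ on the set $\{s>R-\theta_\om(t)\}$ does not exceed $\|u(t)\|\le C$. These sets exhaust $\R\times S^2$ as $t\to\infty$. Thus $\uo,G\in\cL$ and $\eta^2\le E\to0$.

For $t\ge T$ and $|y|\le R$, only $\tau\in[t-T,t]$ contribute to $b$, and
$$h(y)=\int_{t-T}^th'(y-\theta_\om(t)+\theta_\om(\tau))\,(1-\om\cdot v(\tau))\,d\tau.$$
Consequently $b$ is uniformly bounded, and
\begin{equation}\label{bb}
\Big|b(y,\om,t)-\frac{h(y)}{1-\om\cdot v(t)}\Big|\le C\osc(t)\,\one_{|y|\le R}.
\end{equation}
Now \eqref{e1} follows from \eqref{split}, \eqref{bb} and Lemma \ref{LP}. Substituting \eqref{split} into $\cP$, we get
$$\cP=p(t)+\frac12\langle b,\om b\rangle+\frac12\langle\uo,\om\uo\rangle+\cO(\eta(t)+E(t)),$$
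which gives \eqref{e2} by \eqref{bb}. Finally, \eqref{force} and \eqref{split} yield
\begin{equation}\label{fb}
\dot p(t)=f(t)-\iint\om\,b(y,\om,t)h'(y)\,dy\,d\mu,\qquad|f(t)|\le C\eta(t),
\end{equation}
where $f$ is the contribution of $\ui$. This implies \eqref{e3} by \eqref{bb}, since $\int hh'dy=0$.
\end{proof}

\subsection{Relaxation of the Velocity}

\begin{definition}
A \emph{radiationless motion} is a map $Q\in C^1(\R,\R^3)$ such that $\dot Q$ is Lipschitz, $|\dot Q|\le\ov v$ for some $\ov v<1$, and
\begin{equation}\label{rl}
\int_\R h'(s+t-\om\cdot Q(t))\,dt=0,\qquad s\in\R,\ \om\in S^2.
\end{equation}
\end{definition}

The following proposition is the core of the paper. It will be proved in Sections 5--7.

\begin{pro}\label{rig}
There is a number $\ell$, depending only on $Z$, such that for every radiationless motion $Q$ the following holds.

i) Either $\dot Q$ is a nonzero constant, or $\diam Q(\R)\le\ell$.

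ii) If $Q$ is bounded and not constant, then $\Om\Z\subset Z$ for some $\Om>0$.
\end{pro}

Let us derive its consequences for a solution. Since $\dot v$ is bounded, every sequence $t_n\to\infty$ has a subsequence along which $Q_n(t):=q(t_n+t)-q(t_n)$ converges in $C^1_{\rm loc}(\R)$. We call the limits $Q$ the \emph{limit motions}. They are radiationless. Indeed,
$$G(s-\theta_\om(t_n),\om)=\int_{-t_n}^\infty h'(s+t-\om\cdot Q_n(t))\,dt,$$
and the integrand vanishes for $(1-\ov v)|t|>|s|+R$. So the right hand side converges locally uniformly to the continuous function in \eqref{rl}. The left hand side tends to zero in $L^2_{\rm loc}(\R\times S^2)$ because $G\in\cL$.

\begin{pro}\label{rel}
The limit $v_+=\lim_{t\to\infty}q(t)/t$ exists. If $v_+=0$, all limit motions satisfy $\diam Q(\R)\le\ell$. If $v_+\ne0$ or \eqref{NR} holds, then $v(t)\to v_+$.
\end{pro}

\begin{proof}
Suppose first that some limit motion is $Q(t)=wt$ with $w\ne0$. Along the corresponding sequence, $v(t_n)\to w$ and $\osc(t_n)\to0$. Thus $P(w)=P_+$ by \eqref{e2}, and such a $w$ is unique by \eqref{mon}. Fix $L>\ell/|w|$. By Proposition \ref{rig} i), all limit points of $|q(t+L)-q(t)|$ as $t\to\infty$ belong to $[0,\ell]\cup\{L|w|\}$. The set of these limit points is connected and contains $L|w|$, so it reduces to this point. Hence $wt$ is the only limit motion, and $v(t)\to w$.

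Otherwise all limit motions have diameter at most $\ell$. Then $\limsup_{t\to\infty}|q(t+L)-q(t)|\le\ell$ for every $L>0$. This gives $\limsup|q(t)|/t\le\ell/L$, so $q(t)/t\to0$. If \eqref{NR} holds, all limit motions are constant by Proposition \ref{rig} ii), and $v(t)\to0$.
\end{proof}

\section{Mean Velocity of a Radiationless Motion}

Here we prove Proposition \ref{rig} i). Denote by $\cB$ the space of functions $g\in L^\infty(\R)$ with spectrum in $Z$. A bounded function $g$ belongs to $\cB$ if and only if $\vp*g=0$ for all $\vp$ with $\tilde\vp\in C_0^\infty(\R\setminus Z)$. In particular, $h'*g=0$ implies $g\in\cB$.

Two standard facts will be used repeatedly. A bounded function with spectrum in $\{0\}$ is constant. If $\tilde\vp\in C_0^\infty(\R)$, then $\vp$ is entire, and $\vp$ and its derivatives decrease rapidly in every horizontal strip.

Fix an even function $\zeta\ge0$ with $\tilde\zeta\in C_0^\infty(\R)$, $\int\zeta=1$ and $\zeta(0)>0$. Put $\zeta_\ve(t)=\ve\zeta(\ve t)$.

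\begin{lemma}\label{har}
i) For $g\in\cB$ the means $c_\lam(g)=\lim_{L\to\infty}\frac1{2L}\int_{-L}^Le^{-i\lam t}g(t)dt$ exist, and $\tilde g=2\pi\sum_{\lam\in Z}c_\lam(g)\delta_\lam$ in $\cD'(\R)$.

ii) There is $\ell=\ell(Z)$ such that for every nonnegative $g\in\cB$ and every bounded interval $I$,
\begin{equation}\label{harn}
\Big|\int_Ig\,dt-c_0(g)|I|\Big|\le\ell\,c_0(g).
\end{equation}
\end{lemma}

\begin{proof}
For $I=[t_1,t_2]$ we have $|\one_I-\zeta_\ve*\one_I|(t)\le C_\ve\sum_{j=1,2}(1+|t-t_j|)^{-2}$. Hence every bounded function $g$ satisfies
\begin{equation}\label{av}
\Big|\int_I(g-\zeta_\ve*g)\,dt\Big|\le C'_\ve\sup_t\int_t^{t+1}|g|\,d\tau.
\end{equation}
Let $g\in\cB$, and let $\ve$ be small depending on $\lam$ and $Z$. Then $\zeta_\ve*(e^{-i\lam t}g)$ has spectrum in $\{0\}$, so it is a constant $c$. It follows that $\tilde g=2\pi c\,\delta_\lam$ near $\lam$, and \eqref{av} applied to $e^{-i\lam t}g$ shows that $c=c_\lam(g)$.

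In particular, $\zeta_\ve*g=c_0(g)$ with some $\ve=\ve(Z)$. If $g\ge0$, this identity bounds the supremum in \eqref{av} by $C(Z)c_0(g)$, and \eqref{harn} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rig} i)]
\emph{Step i)} Let $t_\om(\theta)$ be the function inverse to $\theta=t-\om\cdot Q(t)$, and let $g_\om:=t_\om'$. Then $1/2\le g_\om\le1/(1-\ov v)$, and \eqref{rl} means that $h'*g_\om=0$. Thus $g_\om\in\cB$. We apply \eqref{harn} to the image of $[t_1,t_2]$ under $t\mapsto\theta$, and divide by $c_0(g_\om)$:
$$\Big|\om\cdot(Q(t_2)-Q(t_1))-\Big(1-\frac1{c_0(g_\om)}\Big)(t_2-t_1)\Big|\le\ell.$$
This holds for all $\om$. Hence $w:=\lim_{t\to\infty}Q(t)/t$ exists, $\om\cdot w=1-1/c_0(g_\om)$, and
$$Q(t)=wt+r(t),\qquad\diam r(\R)\le\ell.$$
If $w=0$, there is nothing more to prove.

\emph{Step ii)} Let $w\ne0$. Put $\ka(\om)=1-\om\cdot w$ and $g_\om^*(y)=g_\om(\ka(\om)y)$. The spectrum of $g_\om^*$ lies in $\ka(\om)Z$. For $\tilde\vp\in C_0^\infty(\R)$, the substitution $\ka(\om)y=t-\om\cdot Q(t)$ gives
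\begin{equation}\label{dop}
(\vp*g_\om^*)(s)=\frac1{\ka(\om)}\int\vp\Big(s-t+\frac{\om\cdot r(t)}{\ka(\om)}\Big)dt.
\end{equation}
Since $r$ is bounded, the right hand side is real analytic in $\om\in S^2$.

Fix $\lam\ne0$. The values $\lam/\ka(\om)$ fill a nondegenerate interval, while $Z$ is closed and discrete. So there are a neighborhood $J$ of $\lam$ and a nonempty open set of directions $\om$ for which $J\cap\ka(\om)Z=\emptyset$. If $\supp\tilde\vp\subset J$, then \eqref{dop} vanishes for these $\om$, and hence for all $\om$ by analyticity. Thus every $g_\om^*$ has spectrum in $\{0\}$ and is constant. Since $g_\om=1/(1-\om\cdot\dot Q)$, we conclude that $\dot Q\equiv w$.
\end{proof}

\section{Bounded Radiationless Motions}

We now pass from the radiation at infinity to the trajectory itself.

\begin{pro}\label{alg}
Let $Q$ be a bounded radiationless motion. Then $f\circ Q\in\cB$ for all $f\in C(\R^3)$.
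\end{pro}

\begin{proof}
Let $\cK$ be the closure of $Q(\R)$, and let $U$ be the unbounded component of $\R^3\setminus\cK$. For $\tilde\vp\in C_0^\infty(\R\setminus Z)$ consider the retarded potential
$$V(x,s)=\int\frac{\vp(s-t-|x-Q(t)|)}{|x-Q(t)|}\,dt.$$
It is locally integrable in $\R^4$ and real analytic in $x\notin\cK$. In the sense of distributions,
\begin{equation}\label{box}
(\pa_s^2-\Delta)V=4\pi\int\vp(s-t)\,\delta(x-Q(t))\,dt.
\end{equation}

\emph{Step i)} We show that $V=0$ for $x\in U$, using the classical expansion of an outgoing field in inverse powers of $r=|x|$, cf. \cite{Fr}. We have $rV(r\om,s)=W(1/r,\om,s-r)$, where
$$W(z,\om,s)=\int\vp\Big(s-t+\frac{1-D}z\Big)\frac{dt}D,\qquad D=\big(1-2z\,\om\cdot Q(t)+z^2Q^2(t)\big)^{1/2}.$$
Since $Q$ is bounded, the functions $1/D$ and $(1-D)/z$ are holomorphic and bounded in a disc $|z|<z_0$, uniformly in $t$ and $\om$. Hence $W=\sum_{n\ge0}z^nW_n(\om,s)$ in this disc, and the series can be differentiated termwise. Its first coefficient is
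$$W_0(\om,s)=\int\vp(s-t+\om\cdot Q(t))\,dt=(\vp*g_\om)(s)=0.$$
For large $r$ the function $V$ solves the free wave equation, which gives
$$2(n+1)\,\pa_sW_{n+1}=-\big(n(n+1)+\Delta_{S^2}\big)W_n.$$
Each $W_n(\om,\cdot)$ is a finite sum of convolutions of derivatives of $\vp$ with bounded functions, so its spectrum does not contain $0$. Therefore $\pa_sW_{n+1}=0$ implies $W_{n+1}=0$, and all the coefficients vanish by induction. Thus $V=0$ for large $|x|$, and then for all $x\in U$ by analyticity.

\emph{Step ii)} A priori $\cK$ might have interior points. We prove that it is in fact an arc of the trajectory. For $x\in U$, the map $t\mapsto t+|x-Q(t)|$ is a diffeomorphism of $\R$ with derivative in $[1-\ov v,2]$. Let $\beta_x$ be the density of the image of the measure $dt/|x-Q(t)|$ under this map. The function $\beta_x$ is positive and bounded, and $\vp*\beta_x=V(x,\cdot)=0$ for all $\vp$ as above. Hence $\beta_x\in\cB$. With $L=(\ell+1)/(1-\ov v)$, inequality \eqref{harn} gives, for every $t_0\in\R$,
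\begin{equation}\label{cmp}
\int_{t_0}^{t_0+1}\frac{dt}{|x-Q(t)|}\le(\ell+2)\,c_0(\beta_x)\le(\ell+2)\int_0^L\frac{dt}{|x-Q(t)|}.
\end{equation}
Put $\Gamma=Q([0,L])$. On the left of \eqref{cmp} we use $|x-Q(t)|\le|x-Q(t_0)|+t-t_0$, and take the supremum over $t_0$. This yields
$$\log\Big(1+\frac1{\dist(x,\cK)}\Big)\le\frac{(\ell+2)L}{\dist(x,\Gamma)},\qquad x\in U.$$
Letting $x$ tend to a point of $\pa U\subset\cK$, we see that $\pa U\subset\Gamma$. Thus $U$ is open and closed in $\R^3\setminus\Gamma$.

The set $\R^3\setminus\Gamma$ is connected. Indeed, the rays which start at a given point outside $\Gamma$ and meet the Lipschitz arc $\Gamma$ cover a null set. So any two points outside $\Gamma$ are joined to almost every third point by segments avoiding $\Gamma$. It follows that $U=\R^3\setminus\Gamma$.

\emph{Step iii)} Now $V=0$ almost everywhere, so the right hand side of \eqref{box} vanishes. This means that $\vp*(f\circ Q)=0$ for $f\in C_0^\infty(\R^3)$. By uniform approximation on $\cK$, the same holds for continuous $f$.
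\end{proof}

\section{Arithmetic Progressions in the Spectrum}

Here we prove Proposition \ref{rig} ii). We rely on the following known results. Let $b\R$ be the Bohr compactification of $\R$, that is, the dual group of $\R$ with the discrete topology.

\begin{theorem}[Cohen \cite{Co}, Rosenthal \cite{Ro}; see also \cite{KL}]\label{CR}
Let $\Lam\subset\R$ be closed and discrete, and suppose that $\one_\Lam$ is the Fourier--Stieltjes transform of a finite complex measure on $b\R$. Then $\Lam$ differs by a finite set from a finite union of progressions $\alpha_j\Z+\beta_j$, $\alpha_j>0$.
\end{theorem}

Namely, Cohen's idempotent theorem places $\Lam$ in the ring of sets generated by the cosets of subgroups of $\R$, and Rosenthal's theorem describes the discrete members of this ring.

\begin{theorem}[Skolem--Mahler--Lech \cite{Le}]\label{SML}
Let $\Sigma(n)=\sum_{j=1}^Jw_jz_j^n$ with $w_j\in\C$ and $z_j\in\C\setminus\{0\}$. Then the set of integers $n\ge0$ with $\Sigma(n)=0$ is the union of a finite set and finitely many infinite arithmetic progressions.
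\end{theorem}

We use it in the following form:
\begin{equation}\label{sml}
\text{if }\Sigma(0)\ne0,\text{ then there is }N\ge1\text{ such that }\Sigma(Nn)\ne0\text{ for all }n\ge1.
\end{equation}
Indeed, suppose that $\Sigma(n_0+dn)=0$ for all $n\ge0$. Grouping the terms with equal $z_j^d$ and using the Vandermonde determinant, we get the same for all $n\in\Z$. Since $\Sigma(0)\ne0$, the number $d$ does not divide $n_0$. So we may take for $N$ a common multiple of the differences of all the progressions which is larger than all elements of the finite set.

\begin{proof}[Proof of Proposition \ref{rig} ii)]
Let $\xi(t)$ be a nonconstant coordinate of $Q(t)$. By Proposition \ref{alg}, $f\circ\xi\in\cB$ for all $f\in C(\R)$.

\emph{Step i) Choice of a level.} The functional $f\mapsto c_0(f\circ\xi)$ is positive, so it is given by a probability measure $m$. Lebesgue almost every $c\in\R$ is a regular value of $\xi$, by Sard's theorem. Almost every $c$ also satisfies $\sup_{r>0}m([c-r,c+r])/r<\infty$, by the differentiation theorem. We choose such a $c$ in the nondegenerate interval $\xi(\R)$. Subtracting it from $\xi$, we may assume that $c=0$. Then $\Lam:=\xi^{-1}(0)$ is nonempty, closed and discrete.

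Take $\phi\in C_0^\infty(\R)$ with $\phi\ge0$ and $\phi(0)=\int\phi=1$. Put $g_n(t)=\phi(n\xi(t))\in\cB$. By the choice of the level,
\begin{equation}\label{lev}
c_0(g_n)+c_0\big(\phi^2(n\xi)\big)+c_0\big(\phi'^{\,2}(n\xi)\big)\le C/n.
\end{equation}

\emph{Step ii) The measure on the level set.} As $n\to\infty$, the measures $ng_n\,dt$ converge vaguely to
$$\nu:=\sum_{t\in\Lam}\frac{\delta_t}{|\dot\xi(t)|}.$$
By \eqref{lev} and \eqref{harn}, their masses on unit intervals are uniformly bounded. So they converge also as tempered distributions, and the spectrum of $\nu$ lies in $Z$.

Along a subsequence, $c_0(ng_n)\to d<\infty$. Then \eqref{harn} gives $|\nu(I)-d|I||\le\ell d$ for the intervals $I$ with endpoints outside $\Lam$. Since $\nu\ne0$, we have $d>0$. Hence $\Lam$ is infinite, and
\begin{equation}\label{wt}
1\le1/|\dot\xi(t)|\le\ell d,\qquad t\in\Lam.
\end{equation}
The Lipschitz function $\dot\xi$ vanishes somewhere between any two points of $\Lam$. So \eqref{wt} implies that the distances between distinct points of $\Lam$ are bounded below.

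\emph{Step iii) Periodicity of the level set.} We have $c_\lam(\dot g_n)=i\lam c_\lam(g_n)$ and $|\dot g_n|\le n|\phi'(n\xi)|$. Bessel's inequality with \eqref{lev}, and the bound \eqref{count}, give respectively
$$\sum_{\lam\in Z}\Big(1+\frac{\lam^2}{n^2}\Big)|c_\lam(g_n)|^2\le\frac Cn,\qquad\sum_{\lam\in Z}\Big(1+\frac{\lam^2}{n^2}\Big)^{-1}\le Cn.$$
By the Cauchy--Schwarz inequality, $\sum_\lam|c_\lam(g_n)|\le C$ uniformly in $n$. Lemma \ref{har} i) now shows that $g_n(t)=\sum_\lam c_\lam(g_n)e^{i\lam t}$ for all $t$.

Thus the $g_n$ are Fourier--Stieltjes transforms of a bounded sequence of measures on $b\R$. Since $g_n\to\one_\Lam$ pointwise, any weak-$*$ cluster point of this sequence has the transform $\one_\Lam$. Hence Theorem \ref{CR} applies. Two progressions with incommensurable differences contain arbitrarily close distinct points outside any finite set, and this is excluded by Step ii). So all the $\alpha_j$ are commensurable. Therefore $\Lam$ differs by a finite set from
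$$\{t_1,\dots,t_J\}+\alpha\Z,\qquad0\le t_1<\dots<t_J<\alpha.$$
Here $J\ge1$, because $\Lam$ is infinite.

\emph{Step iv) The progression.} Put $w_j(\ve)=\int_{t_j+\alpha\Z}\zeta_\ve\,d\nu$. We have $\sum_{k\in\Z}\zeta_\ve(t_j+\alpha k)\to1/\alpha$ as $\ve\to0$. So by \eqref{wt} there is a sequence $\ve\to0$ along which $w_j(\ve)\to w_j\in(0,\infty)$ for all $j$.

Let $n$ be an integer such that $\lam=2\pi n/\alpha\notin Z$. Then $\int\zeta_\ve(t)e^{-i\lam t}d\nu(t)=0$ for small $\ve$, since the spectrum of $\nu$ lies in $Z$. The finite exceptional set contributes $\cO(\ve)$ to this integral. In the limit we obtain
$$\Sigma(n):=\sum_{j=1}^Jw_je^{-2\pi int_j/\alpha}=0.$$
On the other hand, $\Sigma(0)>0$. With $N$ from \eqref{sml}, we conclude that $2\pi Nn/\alpha\in Z$ for all $n\ge1$. Since $Z$ is symmetric and contains $0$, we get $\Om\Z\subset Z$ for $\Om=2\pi N/\alpha$.
\end{proof}

Propositions \ref{rig} and \ref{rel} are now completely proved.

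\section{Time Decay of the Acceleration}

We return to a finite energy solution. For $t\ge T$ and $|y|\le R$, integration by parts gives
$$b(y,\om,t)=\frac{h(y)}{1-\om\cdot v(t)}-\int_{t-T}^th(y-\theta_\om(t)+\theta_\om(\tau))\frac{\om\cdot\dot v(\tau)}{(1-\om\cdot v(\tau))^2}\,d\tau.$$
Let $A:=h*h$. This is an even $C^4$ function supported in $[-2R,2R]$. Substituting the formula for $b$ into \eqref{fb} and using \eqref{Bv}, we obtain
\begin{equation}\label{vol}
B_{v(t)}^{-1}\dot v(t)=f(t)+\int_0^TK(t,\tau)\dot v(t-\tau)\,d\tau,\qquad t\ge T,
\end{equation}
where
\begin{equation}\label{K}
K(t,\tau)=\int\frac{\om\otimes\om}{(1-\om\cdot v(t-\tau))^2}\,A'\big(\theta_\om(t)-\theta_\om(t-\tau)\big)\,d\mu.
\end{equation}
Suppose that $v(t)\to v_+$, and put $B=B_{v_+}$, $\ka=1-\om\cdot v_+$. Then $K(t,\tau)$ converges, uniformly in $\tau\in[0,T]$, to
$$K_+(\tau)=\int\frac{\om\otimes\om}{\ka^2}A'(\ka\tau)\,d\mu.$$
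This function vanishes for $\tau\ge T$, and we extend it by zero to $\tau<0$. The symbol of the limit equation is the entire matrix function
$$M(z)=B^{-1}-\int_0^Te^{-z\tau}K_+(\tau)\,d\tau.$$

\begin{lemma}\label{inv}
If $v_+\ne0$ or \eqref{S} holds, then $M(z)$ is invertible for $\Re z\ge0$.
\end{lemma}

The proof is given in Appendix A. Let $\cD_\si$ denote the class of functions $g$ such that $(1+t)^\si g\in L^2(0,\infty)\cap L^\infty(0,\infty)$.

\begin{pro}\label{acc}
Let $v(t)\to v_+$, and let $v_+\ne0$ or \eqref{S} hold. If $\eta\in\cD_\si$ with $\si>0$, then $\dot v\in\cD_\si$. If $\eta(t)=0$ for large $t$, then $\dot v$ decays exponentially.
\end{pro}

\begin{proof}
\emph{Step i)} Integration by parts shows that $M(z)=B^{-1}+\cO(1/|z|)$ for $\Re z\ge-1$. By Lemma \ref{inv}, there is $\gamma>0$ such that $M^{-1}(z)-B$ is holomorphic and $\cO((1+|z|)^{-1})$ for $\Re z\ge-2\gamma$. By the Paley--Wiener theorem, it is the Laplace transform of a matrix function $H$ supported in $[0,\infty)$ with $e^{2\gamma t}H\in L^2$. Hence $e^{\gamma t}H\in L^1$, and
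\begin{equation}\label{resol}
(B\delta_0+H)*(B^{-1}\delta_0-K_+)=I\delta_0.
\end{equation}
Introduce the positive measures $k_0=\delta_0+\one_{[0,T]}\,dt$ and $k_1=|B|\delta_0+|H|\,dt$. Fix $\ve>0$ so that $\ve\int e^{\gamma t}\,d(k_1*k_0)<1$.

\emph{Step ii)} For $t_0\ge T$ put
$$g=\one_{[t_0,\infty)}\dot v,\qquad\eta_1=\one_{[t_0,\infty)}\eta+\one_{[t_0,t_0+T]}.$$
If $t_0$ is large enough, then
$$|B^{-1}g-K_+*g|\le C\eta_1+\ve\,k_0*|g|\qquad\text{on }\R.$$
For $t\ge t_0+T$ this follows from \eqref{vol} and the convergence of its coefficients. On $[t_0,t_0+T]$ the left hand side is bounded, and for $t<t_0$ it vanishes. By \eqref{resol},
$$|g|\le Ck_1*\eta_1+\ve\,k_1*k_0*|g|.$$
Since $g$ is bounded, we can iterate this inequality. We get
$$|g|\le k*\eta_1,\qquad k:=C\sum_{n\ge0}(\ve k_1*k_0)^{*n}*k_1,\qquad\int e^{\gamma t}\,dk<\infty.$$
The first assertion follows by Young's inequality, because $(1+t)^\si\le(1+t-\tau)^\si(1+\tau)^\si$ for $0\le\tau\le t$. If $\eta_1$ has compact support, then $|g(t)|\le Ce^{-\gamma t}$.
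\end{proof}

\section{Soliton Asymptotics}

We now prove Theorem \ref{main}. Part i) is contained in Proposition \ref{rel}. Under the hypothesis of ii), the same proposition gives $v(t)\to v_+$, and so $\osc(t)\to0$. Then $\ddot q\to0$ by \eqref{e3}. By \eqref{Tsol},
\begin{equation}\label{lip}
\|F_v(\cdot-a)-F_{v'}(\cdot-a')\|_\cF\le C(|v-v'|+|a-a'|),\qquad|v|,|v'|\le\ov v.
\end{equation}
Together with \eqref{e1} this yields
\begin{equation}\label{rr}
\|r_+(t)\|_\cF\le C\big(|v(t)-v_+|+\osc(t)+E^{1/2}(t)\big)\to0.
\end{equation}
This proves ii). It remains to establish iii).

\subsection{Asymptotics for the vector components}

The function $\cT F_v(\cdot-a)$ has compact support by \eqref{Tsol}. We apply \eqref{Tw} to the fields in $X_0$ and integrate against $(1+r)^{2\si-1}dr$. It follows that $(1+|s|)^\si\ui\in\cL$.

Let $t\ge0$. In the region $s+\theta_\om(t)\le R$ we have $1+t\le C(1+|s|)$. In the strip $|s+\theta_\om(t)|\le R$ we also have $1+|s|\le C(1+t)$. Each point $(s,\om)$ stays in this strip during a time at most $T$. By Fubini's theorem, these facts imply $\eta\in\cD_\si$. Proposition \ref{acc} gives $\dot v\in\cD_\si$. Then $\osc\in\cD_\si$ as well, since $\osc(t)\le\int_{t-T}^t|\dot v|\,d\tau$.

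Next, $G$ is bounded and vanishes for $s>R+|q(0)|$. For $s<-R-|q(0)|$ we integrate by parts in \eqref{G}:
\begin{equation}\label{Gb}
G^2(s,\om)=\Big(\int_0^\infty h(s+\theta_\om(t))\frac{\om\cdot\dot v(t)}{(1-\om\cdot v(t))^2}\,dt\Big)^2\le C\int_{|s+\theta_\om(t)|\le R}|\dot v(t)|^2dt.
\end{equation}
Hence $(1+|s|)^\si G\in\cL$, and therefore $E(t)=\cO(t^{-2\si})$.

Letting $t\to\infty$ in \eqref{e2}, we find $P_+=P(v_+)$. So \eqref{e2} and \eqref{mon} give
\begin{equation}\label{vv}
|v(t)-v_+|\le C\big(\osc(t)+\eta(t)+E(t)\big)=\cO(t^{-\si}).
\end{equation}
Let $\si>1/2$. Since $\osc,\eta\in\cD_\si$, the Cauchy--Schwarz inequality yields
$$\int_t^\infty|v(\tau)-v_+|\,d\tau\le C(t^{1/2-\si}+t^{1-2\si})=\cO(t^{1/2-\si}).$$
This is \eqref{rate2} with $a_+=q(0)+\int_0^\infty(v(\tau)-v_+)d\tau$.

\subsection{Asymptotics for the fields}

Inserting these bounds into \eqref{rr}, we get $\|r_+(t)\|_\cF=\cO(t^{-\si})$, which completes \eqref{rate1}. The estimate \eqref{rate3} follows from \eqref{rate1}, \eqref{rate2} and \eqref{lip}.

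If the fields in $X_0$ have compact support, then so has $\ui$, and $\eta(t)=0$ for large $t$. By Proposition \ref{acc} and \eqref{Gb}, the functions $\dot v$, $\osc$ and $E$ decay exponentially. So do all the remainders, by \eqref{vv}, \eqref{rr} and \eqref{lip}. Theorem \ref{main} is proved.\hfill$\Box$

\subsection{Stability in the energy space}

Let us prove Corollary \ref{stab}. As in \cite{KS}, we use the conserved quantity
$$\cH-v\cdot\cP=\big(\sqrt{1+p^2}-v\cdot p\big)+\frac12\iint(1-\om\cdot v)\Big(u-\frac{h_q}{1-\om\cdot v}\Big)^2ds\,d\mu+{\rm const},$$
where $v$ is the velocity of the given soliton. The first term is a convex function of $p$ with a nondegenerate minimum at $p_v$. By \eqref{lip}, at $t=0$ the whole expression exceeds its minimum by $\cO(d^2)$. Hence, for small $d$,
$$|\dot q(t)-v|+\|F(t)-F_v(\cdot-q(t))\|_\cF\le Cd,\qquad t\in\R.$$
Thus $|v_\pm-v|\le Cd$, and $v_\pm\ne0$ if $v\ne0$ and $d$ is small. So Theorem \ref{main} ii) applies. Finally, $\|\Psi_\pm\|_\cF=\lim\|F(t)-F_{v_\pm}(\cdot-q(t))\|_\cF\le Cd$.\hfill$\Box$

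\section{Resonant Densities}

Here we prove Theorem \ref{res}. The functions $h$ and $A$ refer to $\rho$. Passing to $e\rho$ replaces them by $eh$ and $e^2A$, and does not change $R$, $Z$ and $\ell$.

\subsection{Weak coupling}

By Theorem \ref{main}, we may assume that $v_+=0$. By Proposition \ref{rel}, all limit motions then have diameter at most $\ell$. Hence $|q(t)-q(t-\tau)|\le\ell+1$ for $0\le\tau\le T$ and large $t$. For such $t$ the kernel \eqref{K} vanishes when $\tau\ge2R+\ell+1$.

Further, $|B_v\om|^2\le2(1-v^2)(1-\om\cdot v)$, so that
$$\int\frac{|B_v\om|\,d\mu}{(1-\om\cdot v)^2}\le\sqrt{2(1-v^2)}\int\frac{d\mu}{(1-\om\cdot v)^{3/2}}=\frac{\sqrt2}{\pi\big(\sqrt{1+|v|}+\sqrt{1-|v|}\big)}\le\frac1\pi.$$
Since $\om\cdot\dot v=B_v\om\cdot\dot p$ and $f(t)\to0$, equation \eqref{vol} implies
$$\limsup_{t\to\infty}|\dot p(t)|\le\frac{e^2}{e_0^2}\,\limsup_{t\to\infty}|\dot p(t)|,\qquad e_0^{-2}:=\frac{2R+\ell+1}\pi\,\max|A'|.$$
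For $|e|<e_0$ we get $\dot p\to0$. So the limit motions are uniform and bounded, that is, constant. Thus $v(t)\to0$, and the solution scatters by \eqref{e3} and \eqref{rr}. This proves part i).

\subsection{Circular orbits}

\emph{Step i) The field.} Let $\Om\Z\subset Z$. By the Riemann--Lebesgue lemma,
$$\int_0^\infty A'''(\tau)(1-\cos\Om\tau)\,d\tau\to-A''(0)=\|h'\|_{L^2}^2>0,\qquad\Om\to\infty.$$
Replacing $\Om$ by a large integer multiple, we may assume that this integral is positive. For $0<r<1/\Om$ put
$$q(t)=r(\cos\Om t,\sin\Om t,0),\qquad u(s,\om,t)=\int_{-\infty}^th'(s-t+\theta_\om(\tau))\,d\tau.$$
The functions $g_\om$ of Section 5 associated with $q$ have the period $2\pi/\Om$. Since $\widetilde{h'}$ vanishes on $\Om\Z$, we have $h'*g_\om=0$, so $q$ is radiationless.

Let $y=s-\om\cdot q(t)$. Clearly $u=0$ for $y<-R$. For $y>R$ the integral defining $u$ can be extended over all $\tau\in\R$, and it vanishes by \eqref{rl}. Thus $u(t)$ is bounded and compactly supported, so it belongs to $\cL$. It satisfies \eqref{duh}. Consequently $F=e\cT^{-1}u\in C(\R,\cF)$ solves the field equations with the density $e\rho$.

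\emph{Step ii) The force.} The force exerted by $F$ on the particle is $e^2\Phi(t)$, where by \eqref{force}
$$\Phi(t)=\int\om\int_0^\infty A''\big(\tau-\om\cdot(q(t)-q(t-\tau))\big)\,d\tau\,d\mu.$$
A time shift acts on $q$, $u$ and $\Phi$ as a rotation about the third axis. In particular $\|u-h_q\|$ is constant, so $\dot q\cdot\Phi=0$ by Lemma \ref{bal}. The reflection $\om_3\mapsto-\om_3$ shows that $\Phi_3=0$. Therefore $\Phi(t)=-\chi(r)q(t)/r$, where
$$\chi(r)=-\int\om_1\int_0^\infty A''\big(\tau-r\om_1(1-\cos\Om\tau)-r\om_2\sin\Om\tau\big)\,d\tau\,d\mu.$$
This formula defines a $C^1$ function of $r\in\R$. Since $\int\om\,d\mu=0$ and $\int\om\otimes\om\,d\mu=I/(6\pi)$,
$$\chi(0)=0,\qquad\chi'(0)=\frac1{6\pi}\int_0^\infty A'''(\tau)(1-\cos\Om\tau)\,d\tau>0.$$

\emph{Step iii) The radius.} On the circle, $\dot p=-\Om^2q/\sqrt{1-\Om^2r^2}$. So the remaining equation $\dot p=e^2\Phi$ reads
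$$e^2\,\frac{\chi(r)}r\sqrt{1-\Om^2r^2}=\Om^2.$$
The left hand side is continuous in $r$. It tends to $e^2\chi'(0)$ as $r\to0$, and to $0$ as $r\to1/\Om$. Hence a root $r\in(0,1/\Om)$ exists whenever $|e|>e_1:=\Om/\sqrt{\chi'(0)}$. This proves part ii), and $e_0\le e_1$ follows from part i).\hfill$\Box$

\appendix

\section{Invertibility of the matrix $M(z)$}

We prove Lemma \ref{inv}. Put $N(z)=-\int_0^\infty e^{-z\tau}A'(\tau)d\tau$. For $X\in\C^3\setminus\{0\}$,
\begin{equation}\label{MX}
M(z)X\cdot\ov X=B^{-1}X\cdot\ov X+\int\frac{|\om\cdot X|^2}{\ka^3}\,N(z/\ka)\,d\mu,
\end{equation}
and the first term is positive. It suffices to show that \eqref{MX} does not vanish.

\emph{Case $\Re z>0$.} Since $\tilde A=\tilde h^2$, where $\tilde h$ is real and even,
\begin{equation}\label{N}
N(z)=\frac1{2\pi}\int_\R\frac{\xi^2\tilde h^2(\xi)}{\xi^2+z^2}\,d\xi=2\pi\int_{\R^3}\frac{|\hat\rho(k)|^2}{k^2+z^2}\,dk.
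\end{equation}
The identity $2z/(\xi^2+z^2)=(z+i\xi)^{-1}+(z-i\xi)^{-1}$ shows that $\Re(zN(z))\ge0$. Hence \eqref{MX} multiplied by $z$ has a positive real part.

\emph{Case $z=0$.} Here $N(0)=A(0)>0$, so \eqref{MX} is positive.

\emph{Case $z=i\lam$, $\lam\in\R\setminus\{0\}$.} We have $\Im N(i\lam)=\int_0^\infty A'(\tau)\sin\lam\tau\,d\tau=-\lam\tilde h^2(\lam)/2$. So the imaginary part of \eqref{MX} equals
$$-\frac\lam2\int\frac{|\om\cdot X|^2}{\ka^4}\,\tilde h^2(\lam/\ka)\,d\mu,$$
cf. \cite[Section 8]{IKV}. If $v_+\ne0$, then $\lam/\ka\notin Z$ for almost all $\om$, and this integral is nonzero. The same is true if $v_+=0$ and $\lam\notin Z$.

Finally, let $v_+=0$ and $\lam\in Z$. We put $z=\ve+i\lam$ in \eqref{N} and let $\ve\to0+$. The convergence is dominated, since $|k^2+z^2|\ge|k^2-\lam^2|$ and $\hat\rho$ vanishes for $|k|=|\lam|$. We obtain
$$M(i\lam)=\Big(1+\frac{N(i\lam)}{6\pi}\Big)I=\Big(1-\frac13\int\frac{|\hat\rho(k)|^2}{\lam^2-k^2}\,dk\Big)I,$$
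which is invertible by \eqref{S}.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BW} D. Bohm and M. Weinstein, {\it The self-oscillations of a charged particle}, Phys. Rev., {\bf 74} (1948), 1789--1798.

\bibitem{BP} V.S. Buslaev and G.S. Perelman, {\it Scattering for the nonlinear Schr\"odinger equation: states close to a soliton}, St. Petersburg Math. J., {\bf 4} (1993), 1111--1142.

\bibitem{Co} P.J. Cohen, {\it On a conjecture of Littlewood and idempotent measures}, Amer. J. Math., {\bf 82} (1960), 191--212.

\bibitem{Fr} F.G. Friedlander, {\it On the radiation field of pulse solutions of the wave equation}, Proc. Roy. Soc. London A, {\bf 269} (1962), 53--65.

\bibitem{Ger} P. Germain, {\it Finite energy scattering for the Lorentz--Maxwell equation}, Ann. Henri Poincar\'e, {\bf 9} (2008); arXiv:0806.4153.

\bibitem{IKS} V. Imaikin, A. Komech, and H. Spohn, {\it Scattering theory for a particle coupled to a scalar field}, Discrete Contin. Dyn. Syst., {\bf 10} (2004), 387--396.

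\bibitem{Im} V. Imaykin, {\it On global attraction for a particle coupled to a scalar field}, arXiv:2605.23186.

\bibitem{IKS11} V. Imaykin, A. Komech, and H. Spohn, {\it Scattering asymptotics for a charged particle coupled to the Maxwell field}, J. Math. Phys., {\bf 52} (2011), 042701.

\bibitem{IKV} V. Imaykin, A. Komech, and B. Vainberg, {\it Scattering of solitons for coupled wave-particle equations}, J. Math. Anal. Appl., {\bf 389} (2012), 713--740; arXiv:1006.2618.

\bibitem{KL} M.N. Kolountzakis and J.C. Lagarias, {\it Structure of tilings of the line by a function}, Duke Math. J., {\bf 82} (1996), 653--678.

\bibitem{KK07} A.I. Komech and A.A. Komech, {\it Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal., {\bf 185} (2007), 105--142.

\bibitem{KK20} A. Komech and E. Kopylova, {\it Attractors of Hamilton nonlinear partial differential equations}, arXiv:1907.06998.

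\bibitem{KKS} A. Komech, E. Kopylova, and H. Spohn, {\it On global attractors and radiation damping for nonrelativistic particle coupled to scalar field}, St. Petersburg Math. J., {\bf 29} (2018); arXiv:1611.03272.

\bibitem{KS} A. Komech and H. Spohn, {\it Soliton-like asymptotics for a classical particle interacting with a scalar wave field}, Nonlinear Anal., {\bf 33} (1998), 13--24.

\bibitem{KSK} A. Komech, H. Spohn, and M. Kunze, {\it Long-time asymptotics for a classical particle interacting with a scalar wave field}, Comm. Partial Differential Equations, {\bf 22} (1997), 307--335.

\bibitem{Kop} E. Kopylova, {\it On soliton asymptotics for Maxwell--Lorentz equations with rotating particle}, arXiv:2609.25391.

\bibitem{KK23} E. Kopylova and A. Komech, {\it On asymptotic stability of solitons for 2D Maxwell--Lorentz equations}, J. Math. Phys., {\bf 64} (2023).

\bibitem{LP} P.D. Lax and R.S. Phillips, ``Scattering Theory'', Academic Press, New York, 1967.

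\bibitem{Le} C. Lech, {\it A note on recurring series}, Ark. Mat., {\bf 2} (1953), 417--421.

\bibitem{LM} H. Leptin and D. M\"uller, {\it Uniform partitions of unity on locally compact groups}, Adv. Math., {\bf 90} (1991), 1--14.

\bibitem{Mey} Y. Meyer, ``Nombres de Pisot, nombres de Salem et analyse harmonique'', Lecture Notes in Math. 117, Springer, Berlin, 1970.

\bibitem{Ro} H.P. Rosenthal, {\it Projections onto translation-invariant subspaces of $L^p(G)$}, Mem. Amer. Math. Soc., {\bf 63} (1966).

\bibitem{Sch} G.A. Schott, {\it The electromagnetic field of a moving uniformly and rigidly electrified sphere and its radiationless orbits}, Phil. Mag., {\bf 15} (1933), 752--761.

\bibitem{SW} A. Soffer and M.I. Weinstein, {\it Multichannel nonlinear scattering for nonintegrable equations}, Comm. Math. Phys., {\bf 133} (1990), 119--146.

\bibitem{Sp} H. Spohn, ``Dynamics of Charged Particles and Their Radiation Field'', Cambridge University Press, Cambridge, 2004.

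\end{thebibliography}
\end{document}
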